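# Decoding fractal codes at the scale of their distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Local codes without string-like logical operators should tolerate errors that span their lattice. To use this property we need to know their distance, and we need an efficient decoder that attains it. We obtain both for two fractal codes whose linear size $L$ is a power of two. For Haah's cubic code we prove that the distance is $\Theta(L^{\log_2 3})$, and we give a polynomial-time decoder that corrects every error whose weight is below a constant fraction of the distance. For the classical Fibonacci code we find the distance exactly, and we give an $O(n\log n)$-time decoder that corrects every error of weight below half of it. This decoder has the optimal failure exponent for independent noise. Its threshold is $1/2$ for independent noise and, after a preprocessing step, for the spanning noise model of Nixon and Brown. All of the results are analytical.

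**Index terms:** fractal codes, cubic code, code distance, linear-programming decoding, correlated errors.

## I. Introduction

A correlated fault can damage a whole line of qubits. Two-dimensional topological stabilizer codes are vulnerable to such faults because their logical operators are strings. Fractal codes, such as Haah's cubic code [1] and the models of Yoshida [2], have no such operators. They should therefore correct many more than $L$ errors on a lattice of linear size $L$.

Nixon and Brown [3] tested this expectation on the Fibonacci code, a classical analogue of the cubic code. Simulations of their matching decoder gave a failure rate consistent with an exponent of order $L^{1.47}$. They found thresholds of about $0.304$ for independent noise and $0.197$ for noise that also flips entire rows and columns. They left open the distance of the code, a proof that spanning errors can be corrected, and the quantum case that motivated their work.

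Less is known about the cubic code. Haah showed that its distance is superlinear [4, Sec. 6.2], and the best upper bound we have found in the literature is $O(L^2)$. Breuckmann and Eberhardt list the asymptotic scaling as an open problem [5]. Kalachev and Panteleev proved a lower bound $\Omega(L^\alpha)$, with $\alpha\approx1.306$, for a different family of fractal codes [6]. The cubic code has decoders with proven thresholds for stochastic noise [7], [8], but we know of no efficient decoder proven to correct a superlinear number of arbitrary errors on it. Layer codes reach a larger distance and can be decoded efficiently [9], [10], but they are not translation invariant.

Here we prove the following for $L=2^N$.

- **Cubic code.** The distance is $\Theta(3^N)=\Theta(L^{1.584\ldots})$, and a polynomial-time decoder corrects $\Omega(3^N)$ arbitrary errors.
- **Fibonacci code.** The distance is $d=2^{N-1}F_{N+1}=\Theta(L^{1.694\ldots})$, where $F_k$ are the Fibonacci numbers with $F_1=F_2=1$. A near-linear-time decoder corrects fewer than $d/2$ arbitrary errors, and both thresholds of [3] rise to $1/2$.

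Our main observation is a counting inequality. We rescale an undetectable error of the cubic code onto the eight sublattices of doubled spacing. On suitable sets of six sublattices, its total weight at most doubles. However, a logical error survives on all six members of one such set. Every change of scale therefore costs a factor of three. The inequality is local, so it also holds for the solutions of a linear program, and this gives a decoder.

Several ingredients are borrowed. The polynomial formalism, the splitting of the cubic code over $\mathbb F_4$, and its self-similarity are due to Haah [11], [12]. Linear-programming decoding is due to Feldman, Wainwright and Karger [13]; see [14] for its use with quantum codes. Passing reliabilities between levels follows Forney [15], and the Fibonacci decoder is in the spirit of recursive Reed–Muller decoding [16].

Sec. II describes the codes, Sec. III constructs the decoders, and Sec. IV proves their performance. We discuss limitations in Sec. V and runtime in the Appendix.

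## II. The codes

### A. The Fibonacci code

The code $C_N$ has $n=L^2/2$ bits $\sigma(i,k)$, with $(i,k)\in\mathbb Z_L\times\mathbb Z_{L/2}$. Its parity checks are

$$S(i,k)=\sigma(i,k+1)+\sigma(i-1,k)+\sigma(i,k)+\sigma(i+1,k).$$

We regard rows as elements of $Q_N=\mathbb F_2[x]/(x^L+1)$ and put $\tau=x^{-1}+1+x$. Since $\tau^{L/2}=1$, the codewords are the arrays with rows $a,\tau a,\tau^2a,\dots$ for an arbitrary *seed* $a\in Q_N$.

Let $\xi=1+x$, so that $\xi^L=0$. The *valuation* of $a\neq0$ is the exponent of the largest power of $\xi$ that divides it. Translations multiply the seed by powers of the units $x$ and $\tau$, and so preserve its valuation. The only nonzero seed annihilated by $\xi$ is $\xi^{L-1}$, which gives the all-ones codeword.

Fixing the parities of $i$ and $k$ divides the lattice into four *children*. Write $a=a_0(x^2)+xa_1(x^2)$. Because $\tau(x)^2=\tau(x^2)$, for $N\ge2$ the restrictions of a codeword to the children are codewords of $C_{N-1}$. Expanding $\tau a$ shows that their seeds are

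$$a_0,\qquad a_1,\qquad a_0+\xi a_1,\qquad a_1+x^{-1}\xi a_0. \tag{1}$$

**Lemma 1.** *Suppose that a nonzero codeword of $C_N$, $N\ge2$, vanishes on a child. Then its seed has even valuation. Up to translations, the other three children have seeds $b,b,\xi b$ for some $b\ne0$.*

*Proof.* Translate the codeword so that $a_1=0$. Then $a=a_0(x^2)$ has twice the valuation of $a_0$, and (1) gives the remaining seeds with $b=a_0$. ∎

The weight of the pattern grown from a single bit is a familiar cellular-automaton count. We show that no nonzero codeword is lighter.

**Proposition 2.** *The distance of $C_N$ is $d_N=2^{N-1}F_{N+1}$.*

*Proof.* The stated numbers satisfy $d_1=1$, $d_2=4$ and

$$d_N=2d_{N-1}+4d_{N-2},\qquad d_N\le4d_{N-1}. \tag{2}$$

The code $C_1$ is $\mathbb F_2^2$. In $C_2$, a seed of odd weight gives two rows of total weight four, and a nonzero seed of even weight gives two nonzero even rows. So both base cases hold.

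Take $N\ge3$ and a nonzero codeword. If no child vanishes, its weight is at least $4d_{N-1}\ge d_N$. Otherwise Lemma 1 applies, and there are two cases.

- If $\xi b=0$, two children are all ones and the weight is $4^{N-1}\ge d_N$.
- If $\xi b\ne0$, one of $b$ and $\xi b$ has odd valuation. By Lemma 1 its codeword has no vanishing child, so it weighs at least $4d_{N-2}$. The other two nonzero children each weigh at least $d_{N-1}$, and the total is at least $d_N$.

By (1), the seed $1$ has children $1,0,1,x^{-1}\xi$, and the seed $\xi$ has four monomial children. The weight of the codeword with seed $1$ therefore obeys the recurrence in (2), and equals $d_N$. ∎

### B. The cubic code

The cubic code has two qubits at each point of $\Lambda=\mathbb Z_L^3$. For $L=2^N$ it encodes $4L-2$ qubits [11]. We identify binary functions on $\Lambda$ with elements of

$$R=\mathbb F_2[x,y,z]/(x^L+1,\;y^L+1,\;z^L+1),$$

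and set $f=1+x+y+z$ and $g=1+xy+yz+zx$.

A bit-flip error is a pair $(u,v)\in R^2$. Its weight is $t=|u|+|v|$ and its syndrome is $s=fu+gv$. The bit-flip stabilizers are the pairs $(gr,fr)$ with $r\in R$. Phase flips have the same description after inverting the lattice and exchanging the two qubits. The two types of error can be decoded separately, so we treat only bit flips.

We extend the coefficients to $\mathbb F_4=\{0,1,\omega,\omega^2\}$, with a bar denoting conjugation, and put $\ell=1+\omega x+\omega^2y$. Expansion gives

$$h:=g+(x+y)f=1+x+y+x^2+xy+y^2=\ell\bar\ell .$$

Define

$$U=u+(x+y)v,\qquad V=\bar\ell v,\qquad\text{so that}\qquad s=fU+hv=fU+\ell V. \tag{3}$$

The pair $(U,V)$ is nonzero on at most $3t$ points.

Let $\xi=1+x$, $\eta=1+y$ and $\zeta=1+z$. Then $f=\xi+\eta+\zeta$, $\ell=\omega\xi+\omega^2\eta$ and $\bar\ell=\omega^2\xi+\omega\eta$ are independent linear forms. Taking $L$-th powers is additive, so

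$$R\otimes\mathbb F_4=\mathbb F_4[f,\ell,\bar\ell]/(f^L,\ell^L,\bar\ell^L). \tag{4}$$

**Lemma 3.** *If $s=0$, $\ell^{L-1}U=0$ and $f^{L-1}v=0$, then $(u,v)$ is a stabilizer.*

*Proof.* By (4), $v=fr$ for some $r$. Put $U'=U+hr$. Then $fU'=s=0$ and $\ell^{L-1}U'=0$. As $U$ is binary, conjugation gives $\bar\ell^{L-1}U=0$, and hence $\bar\ell^{L-1}U'=0$.

Every monomial of $U'$ in the variables of (4) is thus divisible by $f^{L-1}\ell\bar\ell$. Write $U'=hf^{L-1}r'$ and $r''=r+f^{L-1}r'$, so that $(U,v)=(hr'',fr'')$. Projecting $R\oplus\omega R$ onto its first summand, we may take $r''$ to be binary. Finally $u=U+(x+y)v=gr''$. ∎

**Proposition 4.** *The distance of the cubic code is at most $2\cdot3^N$.*

*Proof.* For nonzero $c\in\mathbb F_4$, take the binary polynomials $v=c\,\ell^{L-1}+\bar c\,\bar\ell^{L-1}$ and $u=(x+y)v$. Then $U=0$ and $hv=0$, so $s=0$. By (4), $f^{L-1}v\ne0$, so $(u,v)$ is not a stabilizer.

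The product $\ell^{L-1}=\prod_{j<N}\ell^{2^j}$ has at most $3^N$ nonzero coefficients. Each contributes to $v$ for two of the three values of $c$. Some $c$ therefore gives $|v|\le2\cdot3^{N-1}$, and $t\le3|v|$. ∎

### C. Sublattices of the cubic code

A *node of depth $j$* is a coset of $2^j\Lambda$. The root is $\Lambda$, and the leaves, at depth $N$, are single points. A node of depth $j<N$ has eight children. Two children are *antipodal* if they differ by $2^j(1,1,1)$. Deleting one of the four antipodal pairs leaves a *sextet*.

A *descent* is a random path $\nu_0,\nu_1,\dots,\nu_N$ from the root to a leaf. It is specified by fixing a sextet at every node, and at each step it moves to a uniformly random member of the current sextet.

Let $e_0=0$, let $e_1,e_2,e_3$ be the unit vectors, and let $(\lambda_0,\dots,\lambda_3)=(1,\omega,\omega^2,0)$. The *corners* of $q\in\Lambda$ at depth $j$ are the points $q_i=q-2^je_i$. For any function $W$ on $\Lambda$,

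$$(f^{2^j}W)(q)=\sum_iW(q_i),\qquad(\ell^{2^j}W)(q)=\sum_i\lambda_i^{2^j}W(q_i).$$

We will use two elementary facts. The four numbers $\lambda_i^{2^j}$ are distinct. Also, if $q$ lies in a depth-$j$ node, then the four points $q+2^je_i$ lie in children from four different antipodal pairs. Exactly three of them belong to any given sextet.

For $0\le j\le N$ we define the rescaled error and syndrome by

$$E_j=(U_j,V_j)=(\ell^{2^j-1}U,\;f^{2^j-1}V),\qquad s_j=(f\ell)^{2^j-1}s .$$

Eq. (3) gives $f^{2^j}U_j+\ell^{2^j}V_j=s_j$. Thus, for $j<N$,

$$\sum_i\big[U_j(q_i)+\lambda_i^{2^j}V_j(q_i)\big]=s_j(q), \tag{5}$$

$$E_{j+1}(q)=\sum_i\big(\lambda_i^{2^j}U_j(q_i),\;V_j(q_i)\big). \tag{6}$$

We write $P^{[r]}$ for the set of points within sup-norm distance $r$ of a set $P$.

## III. Decoders

### A. A recursive decoder for the Fibonacci code

Repeated division into children produces sublattices that carry copies of $C_j$. We say that these have *level* $j$. A *selection* in a sublattice of level $j\ge3$ consists of either

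- (a) two children, or
- (b) one child, together with one grandchild inside each of the other three children.

There are $6+4\cdot4^3=262$ selections.

**Lemma 5.** *At most two codewords take prescribed values on a selection.*

*Proof.* Consider a nonzero codeword that vanishes on the selection. By Lemma 1, the children other than the first selected child have seeds $b,b,\xi b$.

In case (a) we must have $\xi b=0$, which leaves one possibility for the codeword. In case (b) the codeword with seed $b$ has a vanishing child, so $b$ has even valuation. Then $\xi b$ is nonzero and has odd valuation. Its codeword has no vanishing child, which is a contradiction. ∎

Let $j_0=\max(2,\lfloor\log_2\log_2N\rfloor)$. The decoder estimates the codeword on every sublattice, working upwards.

1. At levels $j_0-1$ and $j_0$, it finds a codeword nearest to the received word by exhaustive search.
2. At each higher level, it lists all codewords that agree with the earlier estimates on some selection. It keeps the one nearest to the received word, or zero if the list is empty.

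If only the syndrome is given, any word with that syndrome serves as the received word.

### B. A linear program for the cubic code

The variables of our program are local probability distributions.

- For every $j\le N$ and $q\in\Lambda$ there is a distribution $\mu_{j,q}$ on $\mathbb F_4^2$, which represents $E_j(q)$.
- For every $j<N$ and $q\in\Lambda$ there is a distribution on the quadruples of corner values that satisfy (5). Its four marginals must be the $\mu_{j,q_i}$, and its image under (6) must be $\mu_{j+1,q}$.

We minimise $\sum_q[1-\mu_{0,q}(0)]$. This program depends only on the syndrome.

For the analysis, let $w_j(q)=1-\mu_{j,q}(E_j(q))$ be the probability assigned to incorrect values, and let $w_j(P)=\sum_{q\in P}w_j(q)$. The true error gives a feasible point of cost at most $3t$. Moreover, $w_0(q)=1-\mu_{0,q}(0)$ except at the at most $3t$ points where $E_0(q)\ne0$. An optimal point therefore satisfies

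$$w_0(\Lambda)\le6t. \tag{7}$$

The next lemma is the counting inequality described in the Introduction.

**Lemma 6.** *For every feasible point, every descent and every $P\subseteq\Lambda$,*

$$\mathbb E\,w_j(\nu_j\cap P)\le3^{-j}\,w_0\big(P^{[2^j-1]}\big).$$

*Proof.* Fix $j<N$ and let $\psi_i(\delta)=\delta'+\lambda_i^{2^j}\delta''$ for $\delta=(\delta',\delta'')\in\mathbb F_4^2$. A nonzero $\delta$ is annihilated by at most one of these four forms. Define the charge

$$\chi_i(\delta)=\begin{cases}0&\text{if }\delta=0,\\ 1&\text{if }\delta\ne0\text{ and }\psi_i(\delta)=0,\\ 1/2&\text{otherwise.}\end{cases}$$

Draw a quadruple from the distribution at $(j,q)$ and subtract the true corner values. By (5), the differences satisfy $\sum_i\psi_i(\delta_i)=0$. If exactly one $\delta_i$ is nonzero, its charge is $1$. If two or more are nonzero, their charges sum to at least $1$. If all vanish, then (6) returns the true value of $E_{j+1}(q)$. Hence

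$$w_{j+1}(q)\le\sum_i\mathbb E\,\chi_i(\delta_i).$$

The law of $\delta_i$ depends only on $j$ and the point $q_i$.

Now fix a depth-$j$ node $\nu$ and a sextet of its children. Sum this inequality over the points $q\in P$ that lie in the sextet. All of their corners lie in $\nu\cap P^{[2^j]}$. Each point is a corner of at most three such $q$, with three different indices $i$. For a nonzero difference, those charges total at most $1+\frac12+\frac12=2$. Therefore

$$\frac16\sum_{\alpha\in\text{sextet}}w_{j+1}(\alpha\cap P)\le\frac13\,w_j\big(\nu\cap P^{[2^j]}\big).$$

Iterating this bound proves the lemma. ∎

We round the solution by letting $\hat E_j(q)=(\hat U_j(q),\hat V_j(q))$ be a most probable value under $\mu_{j,q}$. An incorrect estimate requires $w_j(q)\ge1/2$. By Markov's inequality and Lemma 6,

$$\Pr\big[\hat E_j\ne E_j\text{ somewhere on }\nu_j\cap P\big]\le2\cdot3^{-j}\,w_0\big(P^{[2^j-1]}\big). \tag{8}$$

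### C. Reading out a function

We next need to repair the rounded estimates. Let $W:\Lambda\to\mathbb F_4$ be unknown. We are given an estimate $\hat W$ and, for each $j<N$, an estimate $\hat c_j$ of the pair of functions

$$c_j=(f^{2^j}W,\;\ell^{2^j}W).$$

Let $K=\{-2,\dots,2\}^3$. A *pattern at $(j,q)$* is a map $\varphi:K\to\mathbb F_4$ that satisfies the check

$$\Big(\sum_i\varphi(k-e_i),\ \sum_i\lambda_i^{2^j}\varphi(k-e_i)\Big)=\hat c_j(q+2^jk)$$

whenever all four points $k-e_i$ lie in $K$. Under $k\mapsto q+2^jk$, the eight parity classes of $K$ correspond to the children of the depth-$j$ node containing $q$. We use the words antipodal and sextet for these classes too.

**Lemma 7.** *If two patterns at $(j,q)$ differ at $0$, they differ somewhere in every class of some sextet.*

*Proof.* Their difference $\varphi$ satisfies the checks with right-hand side zero. Since the $\lambda_i^{2^j}$ are distinct, if $\varphi$ vanishes at two points of a check then it vanishes at all four. It suffices to show that vanishing on two distinct, non-antipodal classes forces $\varphi(0)=0$.

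Label a point $k$ by the even subset of $\{0,1,2,3\}$ whose intersection with $\{1,2,3\}$ lists the odd coordinates of $k$. Label the check at $k$ by the odd subset with the same intersection. A check involves one point from each of the four labels adjacent to its own in the four-dimensional hypercube. Likewise, a point belongs to one check of each adjacent label. Antipodal classes have complementary labels.

By the symmetry of the hypercube, we may suppose that $\varphi$ vanishes on the classes $\emptyset$ and $\{0,1\}$. The points of a check are within distance one of each other. Checks labelled $\{0\}$ and $\{1\}$ therefore force $\varphi$ to vanish on the classes $\{0,2\},\{0,3\},\{1,2\},\{1,3\}$ within $\{-1,0,1\}^3$. If $0$ belongs to one of the remaining classes, $\{2,3\}$ or $\{0,1,2,3\}$, then a check labelled $\{2\}$ or $\{0,1,2\}$, respectively, forces $\varphi(0)=0$. ∎

The *read-out* assigns a cost in $[0,1]$ to each possible value $a\in\mathbb F_4$. Set $\kappa_N(q,a)=0$ if $a=\hat W(q)$, and $\kappa_N(q,a)=1$ otherwise. For $j<N$, set

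$$\kappa_j(q,a)=\min_{\varphi:\,\varphi(0)=a}\ \max_{\text{sextets}}\ \frac16\sum_{\alpha\in\text{sextet}}\ \max_{k\in\alpha}\ \kappa_{j+1}\big(q+2^jk,\varphi(k)\big).$$

The minimum is over patterns at $(j,q)$, and is taken to be $1$ if there is none. The output at $q$ is a value $a$ that minimises $\kappa_0(q,a)$.

To analyse the read-out on a set $P$, we *mark* a leaf if $\hat W\ne W$ there. We mark a node $\nu$ of depth $j<N$ if $\hat c_j\neq c_j$ somewhere on $\nu\cap P^{[2^{j+2}]}$. Let $\Pi(P)$ be the largest probability, over all descents, of visiting a marked node.

**Lemma 8.** *For $a\ne a'$ we have $\kappa_0(q,a)+\kappa_0(q,a')\ge1$. For $q\in P$ we have $\kappa_0(q,W(q))\le\Pi(P)$. In particular, if $\Pi(P)<1/2$, the read-out is correct at every point of $P$.*

*Proof.* We prove the first claim for every $\kappa_j$ by downward induction. It is clear for $j=N$, and also when either value has no pattern. Otherwise take minimising patterns for $a$ and $a'$, and the sextet supplied by Lemma 7. Each class of this sextet contains a point where the patterns differ. At that point the two costs at depth $j+1$ sum to at least one. Averaging over the sextet proves the claim.

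For the second claim, define $\pi(\nu)=1$ on marked nodes and $\pi(\nu)=0$ on unmarked leaves. On other nodes, let $\pi(\nu)$ be the largest average of $\pi$ over a sextet of children. Then $\pi(\Lambda)=\Pi(P)$. We show by downward induction that

$$\kappa_j(q,W(q))\le\pi(\nu)\qquad\text{for }\nu\text{ of depth }j\text{ and }q\in\nu\cap P^{[2^{j+1}]}.$$

This is clear for leaves and for marked nodes. For any other node, the points $q+2^jk$ with $k\in K$ lie in $\nu\cap P^{[2^{j+2}]}$, where $\hat c_j=c_j$. Thus $\varphi(k)=W(q+2^jk)$ is a pattern. The induction hypothesis applies at all of its points and bounds its cost by $\pi(\nu)$. ∎

### D. Finding a correction

By Lemma 3, it suffices to find $U_N=\ell^{L-1}U$ and $B=f^{L-1}v$. After solving the linear program, the decoder takes four steps.

**Step 1.** Read out $U_N$ and $V_N$, starting from their rounded estimates. In both cases every $c_j$ is known exactly, because (3) and (4) give

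$$fU_N=\ell^{L-1}s,\qquad\ell U_N=0,\qquad fV_N=0,\qquad\ell V_N=f^{L-1}s. \tag{9}$$

We have $V_N=\bar\ell B=\omega^2\xi B+\omega\eta B$ with $B$ binary, so $V_N$ determines $\xi B$ and $\eta B$. Since $fB=0$, it also determines $\zeta B$. This fixes $B$ up to the addition of the all-ones function. The next two steps find this last bit.

**Step 2.** Read out $W=V_{N-1}$, starting from $\hat V_{N-1}$. For $j<N$, the identity $f^{2^j}U_j+\ell^{2^j}V_j=s_j$ gives

$$c_j=\big(f^{L/2}V_j,\ \ f^{L/2}U_j+f^{L/2-2^j}s_j\big). \tag{10}$$

We obtain $\hat c_j$ by substituting $\hat E_j$ for $E_j$.

**Step 3.** Let $B'=f^{L/2-1}v$, so that $V_{N-1}=\bar\ell B'$. As in Step 1, the value $V_{N-1}(q)$ determines $(\xi B')(q)$ and $(\eta B')(q)$. In addition,

$$\zeta B'=\xi B'+\eta B'+f^{L/2}v. \tag{11}$$

Since $B=(\xi^{L/2}+\eta^{L/2}+\zeta^{L/2})B'$, telescoping gives

$$B(q)=\sum_{m=0}^{L/2-1}\big[(\xi B')(q-me_1)+(\eta B')(q-me_2)+(\zeta B')(q-me_3)\big]. \tag{12}$$

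Evaluate (12) at every $q$ using the output of Step 2, omitting the term $f^{L/2}v$ from (11). Of the two candidates for $B$, keep the one that agrees with the majority of these values.

**Step 4.** By Gaussian elimination over $\mathbb F_2$, find a pair $(\hat u,\hat v)$ with syndrome $s$ and with the values of $U_N$ and $B$ just obtained. If those values are correct, Lemma 3 shows that this pair differs from the error by a stabilizer.

The decoder reports failure if any step has no solution.

## IV. Results

### A. Arbitrary errors on the cubic code

**Theorem 9.** *Let $L=2^N$ and $c=1/(2\cdot10^5)$. The decoder of Secs. III-B to III-D corrects every error of weight at most $c\,3^N$ in polynomial time. The distance of the cubic code satisfies*

$$c\,L^{\log_23}<d\le2\,L^{\log_23}.$$

*Proof.* Suppose that $t\le c\,3^N$. In Step 1 only leaves can be marked. Eqs. (7) and (8) give $\Pi(\Lambda)\le12t/3^N<1/2$, so this step succeeds by Lemma 8.

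For Step 2, let $P$ be one of the $L^2$ lines parallel to a given axis. Let $\tilde P$ be the union of its four translates $P-(L/2)e_i$.

Suppose that a node $\nu$ of depth $j<N$ is marked. Translation by $(L/2)e_i$ preserves $\nu$. Eq. (10) then shows that $\hat E_j$ is incorrect somewhere on $\nu\cap\tilde P^{[2^{j+2}]}$. If a leaf is marked, then $\hat E_{N-1}$ is incorrect somewhere on its parent. Eqs. (7) and (8) and a union bound give

$$\Pi(P)\le\frac{36t}{3^N}+2\sum_{j<N}3^{-j}\,w_0\big(\tilde P^{[5\cdot2^j-1]}\big).$$

A fixed point lies in $\tilde P^{[5\cdot2^j-1]}$ for at most $4(10\cdot2^j)^2$ choices of the line. This is a fraction at most $400\cdot4^{j-N}$ of them. The average of $\Pi(P)$ over the lines is therefore at most

$$\frac{36t}{3^N}+\frac{4800\,t}{4^N}\sum_{j<N}\Big(\frac43\Big)^j\le\frac{14436\,t}{3^N}.$$

By Markov's inequality and Lemma 8, the fraction of these lines on which Step 2 makes any mistake is at most $28872\,t/3^N$.

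The estimate of $B(q)$ in Step 3 is correct if two conditions hold. Step 2 must be correct on the three axis-parallel lines through $q$. Also, the line in direction $e_3$ must avoid the support of $f^{L/2}v$, which has at most $4t$ points. The fraction of points $q$ at which the estimate is incorrect is thus at most

$$\frac{3\cdot28872\,t}{3^N}+\frac{4t}{4^N}\le\frac{86620\,t}{3^N}<\frac12 .$$

The majority vote returns $B$, and Step 4 succeeds. The runtime is given in the Appendix.

A nontrivial logical operator has the same syndrome as the empty error, so the decoder cannot correct both. Hence $d>c\,3^N$. The upper bound is Proposition 4. ∎

In particular, the decoder corrects any error supported on $o(L^{\log_2(3/2)})$ paths of length $O(L)$, whatever their shapes, once $L$ is large enough.

The small value of $c$ comes from the single bit found in Steps 2 and 3. Step 1 succeeds whenever $t<3^N/24$. There is a corresponding sharper statement about the distance.

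**Corollary 10.** *With the possible exception of one logical class, every nontrivial bit-flip logical operator has weight at least $3^{N-1}$.*

*Proof.* Let $s=0$. If $E_N=0$, then $U_N=0$ and $B$ is constant. By Lemma 3 this accounts for at most one nontrivial class.

Otherwise, take a nonzero $W\in\{U_N,V_N\}$. By (9), all of its $c_j$ vanish. Apply Lemma 8 with $\hat W=0$ and $\hat c_j=0$. Then $\kappa_0(q,0)=0$ for all $q$, which forces $\Pi(\Lambda)=1$. So some descent ends in the support of $E_N$ with certainty.

Now apply Lemma 6 to the feasible point concentrated on zero. For this point, $w_j$ is the indicator of the support of $E_j$. We obtain $1\le3^{-N}\cdot3t$. ∎

### B. Arbitrary and independent errors on the Fibonacci code

For a flip probability $0<p<1/2$, let $\beta=2\sqrt{p(1-p)}<1$. We use the standard bound that at least half of $m$ given bits flip with probability at most $\beta^m$.

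**Theorem 11.** *The decoder of Sec. III-A runs in time $O(n\log n)$ and corrects every error of weight less than $d_N/2$. For independent noise with any fixed $0<p<1/2$,*

$$p_{\rm fail}=\beta^{(1+o(1))d_N}.$$

*No decoder has a larger exponent.*

*Proof.* Call a sublattice of level $j\geq j_0-1$ *bad* if at least one of the following holds.

1. The error on it is not the unique lightest word with its syndrome.
2. $j>j_0$ and all four children are bad.
3. $j>j_0$, two children are bad, and a third child has four bad children.

We show by induction that the estimate is correct on every sublattice that is not bad. This is clear for $j\le j_0$. For $j>j_0$, some child is not bad. Either a second child is not bad, or each of the other three has a child that is not bad. In both cases the estimates are correct on some selection. The true codeword is then on the list, and it is chosen because condition 1 fails.

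Next, a bad sublattice of level $j$ contains at least $d_j/2$ errors. Under condition 1, the error covers at least half the support of a nonzero codeword. Under conditions 2 and 3, induction gives at least $2d_{j-1}$ and $d_{j-1}+2d_{j-2}$ errors, respectively. Both are at least $d_j/2$ by (2). This proves the statement about arbitrary errors.

For independent noise, let $b_j$ be the probability that a level-$j$ sublattice is bad. There are $2^{2^j}$ codewords, and disjoint sublattices are independent. Hence

$$b_j\le2^{2^j}\beta^{d_j}+b_{j-1}^4+12\,b_{j-1}^2b_{j-2}^4,$$

where only the first term is present for $j\le j_0$.

Fix $0<\varepsilon<1$. Since $d_j/2^j\to\infty$ and $j_0\to\infty$, for large $N$ we have $2^{2^j}\beta^{\varepsilon d_j}\le1/4$ at every level $j\ge j_0-1$. Induction, using (2) and $\frac14+\frac1{16}+\frac{12}{64}=\frac12$, gives

$$b_j\le\tfrac12\,\beta^{(1-\varepsilon)d_j}.$$

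Conversely, pair each codeword with its sum with a fixed codeword of weight $d=d_N$, which is even for $N\geq2$. If exactly half of those $d$ bits flip, the two paired codewords are equally likely. On a uniformly random codeword, any decoder therefore fails with probability at least

$$\frac12\binom d{d/2}\big(p(1-p)\big)^{d/2}\ge\frac{\beta^d}{2(d+1)}.$$

The runtime is given in the Appendix. ∎

### C. Spanning noise

In the spanning model of [3], every row, every column and every individual bit is flipped independently with probability $p$.

**Theorem 12.** *For every fixed $0<p<1/2$, the Fibonacci code can be decoded under spanning noise in time $O(n\log n)$ with $p_{\rm fail}=e^{-\Omega(L)}$. The threshold is therefore $1/2$.*

*Proof.* Let $\rho(k)$ and $\gamma(i)$ indicate the flipped rows and columns. Their contribution to the measured syndrome $S$ is

$$T(i,k)=\rho(k)+\rho(k+1)+\gamma(i-1)+\gamma(i+1).$$

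As $T$ is the sum of a function of $i$ and a function of $k$, three sets of majority votes determine it.

1. Estimate $T(i,0)+T(0,0)$ from the values $S(i,k)+S(0,k)$ with $k$ even.
2. Estimate $T(0,k)+T(0,0)$ from the values $S(i,k)+S(i,0)$ with $i$ divisible by four.
3. Estimate $T(0,0)$ from the values $S(0,k)$ with $k$ even, after subtracting the results of the second set.

There are at most $3L/2$ majorities, each with $L/4$ votes. Each vote is corrupted by the parity of at most eight individual flips. Within one majority, the votes involve disjoint sets of bits. By Hoeffding's inequality, we recover $T$ except with probability

$$\tfrac32L\exp\!\big[-(1-2p)^{16}L/8\big].$$

Next we choose the lightest pair $(\rho,\gamma)$ that produces $T$. A pair that produces zero satisfies

$$\rho(k)+\rho(k+1)=\gamma(i-1)+\gamma(i+1)=\epsilon$$

for a constant $\epsilon$. It is determined by $\epsilon,\rho(0),\gamma(0),\gamma(1)$, so there are at most $15$ nonzero pairs of this kind. Each has weight at least $L/2$. Indeed, if $\epsilon=1$ then $\gamma$ has weight $L/2$. If $\epsilon=0$, then $\rho$ is constant and $\gamma$ is constant on each parity class. The true pair is thus the unique lightest one except with probability $15\beta^{L/2}$.

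Removing these rows and columns leaves exactly the individual flips, to which we apply Theorem 11. A union bound completes the proof. At $p=1/2$ the received word is independent of the codeword, so no larger threshold is possible. ∎

## V. Discussion

We have determined the distance scaling of two fractal codes and shown that efficient decoders attain it. For the Fibonacci code, the correction radius, the failure exponent for independent noise, and both thresholds are optimal. For the cubic code, the distance and the correction radius are determined up to constant factors. This answers the question of [5] for sizes that are powers of two, and it extends the protection against spanning errors studied in [3] to a quantum fractal code.

The results have limits. They assume $L=2^N$ and perfect syndrome measurements, and other sizes of the cubic code may have a different distance. The constants in Theorem 9 and in the runtime of the read-out are far from practical. Theorems 11 and 12 make asymptotic statements about random noise, and do not imply an advantage over matching at the sizes simulated in [3].

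It would be useful to improve the constant for the exceptional class in Corollary 10, and to replace the linear program with message passing. It also remains open whether an efficient decoder for the cubic code can achieve a failure rate $\exp[-\Omega(L^{\log_23})]$ at a constant rate of independent noise.

## Appendix: Runtime

**Fibonacci code.** Exhaustive search examines at most $\max(16,N)$ codewords per sublattice, for a total cost of $O(nN)$.

Consider a sublattice of level $j>j_0$. Applying (1) twice expresses all sixteen grandchild seeds as fixed $Q_{j-2}$-linear forms in the four grandchild seeds of the bottom row. A selection thus imposes at most eight linear equations on four unknowns in $Q_{j-2}$.

In this ring, an element of least valuation in a set divides all the others. Row and column elimination with such pivots diagonalises the system using $O(1)$ multiplications and divisions. Each takes $O(4^j)$ operations in the basis of powers of $\xi$, as does the change to that basis. By Lemma 5 there are at most $524$ candidates, and each is encoded and compared with the received word in $O(4^j)$ operations. Every level therefore costs $O(n)$, giving $O(n\log n)$ in total. The preprocessing in Theorem 12 costs $O(n)$.

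**Cubic code.** The linear program has $O(L^3N)$ variables and constraints, with coefficients in $\{0,\pm1\}$, so it can be solved exactly in polynomial time. A read-out examines a bounded number of patterns for each of the $L^3N$ pairs $(j,q)$. Its costs are rational numbers with denominators dividing $6^N$. The remaining steps are polynomial multiplications, sums along lines, and Gaussian elimination on $O(L^3)$ unknowns.
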